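\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\M}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\m}{\mathfrak m}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}
\title[The Ionescu--Wainger Theorem on Adeles]{The Ionescu--Wainger Theorem on Adeles: Optimal Constants and Noncommutative Ergodic Averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of the best constant in the Ionescu--Wainger multiplier theorem for the fractions with denominator at most $N$. For $1<p<\infty$, $p\neq2$, its logarithm is comparable to $\log N/\log\log N$. The loss cannot be avoided by smoothing the cutoff or by enlarging the denominators polynomially. The upper bound holds for operator-valued functions as well. As a consequence, Bourgain's maximal and pointwise ergodic theorems along polynomials hold in noncommutative $L^p$ spaces for every $1<p<\infty$.
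\end{abstract}
\maketitle

\section{Introduction}

The Fourier multipliers of discrete harmonic analysis are concentrated near rationals with small denominators. Their study leads to the inequality
\begin{equation}\label{IW}
\Big\|\sum_{\theta\in\cR_N}m(\cdot-\theta)\Big\|_{\ell^p(\Z^d)\to\ell^p(\Z^d)}\le \mathbf C\,\|m\|_{L^p(\R^d)\to L^p(\R^d)},
\end{equation}
where $\cR_N$ is the set of fractions with denominator at most $N$, the symbol $m$ is supported near the origin, and the norms are multiplier norms. Magyar, Stein and Wainger \cite{MSW} treated the case in which $\cR_N$ is replaced by a subgroup. Ionescu and Wainger \cite{IW} obtained a power of $\log N$, after enlarging $\cR_N$ to a set whose denominators reach $\exp(N^\rho)$. For such enlarged sets the loss was reduced in \cite{M}, \cite{MSZ} and removed by Tao \cite{Tao}. For $\cR_N$ itself, Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW} proved \eqref{IW} with
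$\mathbf C=N^{C\log\log\log N/\log\log N}$. This is the best bound known to us. It leaves open the true size of $\mathbf C$, and in particular whether $\mathbf C$ can be bounded or polylogarithmic, as it is for the enlarged sets. We show that it cannot, and that for $p\ne2$ the best constant satisfies
\[
N^{c/\log\log N}\le\mathbf C\le N^{C/\log\log N}.
\]

A second motivation comes from operator algebras. Junge and Xu \cite{JX2} extended the classical ergodic theorems to noncommutative $L^p$ spaces. For the polynomial averages of Bourgain \cite{B}, Chen, Hong and Wang \cite{CHW} proved the noncommutative maximal inequality along powers $n^D$ in the range $p>(1+\sqrt5)/2$, the widest range known to us; see \cite{CHL} for discrete spherical averages. Our upper bound in \eqref{IW} holds for operator-valued functions. It gives the maximal inequality and the pointwise theorem for all $1<p<\infty$ and all integer polynomials.

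Parts of our argument resemble the work of Torba and Z\'u\~niga-Galindo \cite{TZ} on the adelic heat equation. They compute the Fourier transform of a radial function by expressing spheres through compact open subgroups, whose volumes are governed by the Chebyshev function. We use a similar formula, with the product of the local absolute values in place of their maximum. The expansion into subgroups supplies the $L^\infty$ endpoint in our upper bound, solutions of a different heat equation supply the lower bound, and the subgroups that control the large scales in the ergodic theorem are balls in the metric of \cite{TZ}.

Several ingredients are borrowed. The passage from $\Z$ to $\R\times\Zh$, the sampling identity and the random colouring of the primes follow \cite{Tao}. In place of the sunflower lemma used there we iterate Rosenthal's inequality, as is done for $U$-statistics \cite{GLZ} and, with rows and columns, for Khintchine's inequality \cite{HP}. The lower bound is a quantitative form of the holomorphy of Ornstein--Uhlenbeck multipliers \cite{HMM}. The division into small and large scales in the ergodic theorem is that of \cite{MST}.

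Section \ref{S2} contains the notation and the results we quote. In Section \ref{S3} we lift functions from $\Z^d$ to the adeles and estimate the lift, see Theorem \ref{Tlift}. In Section \ref{S4} we deduce the multiplier theorem, see Theorem \ref{Tupper}. In Section \ref{S5} we prove the matching lower bound, see Theorem \ref{Tlower} and Corollary \ref{Csharp}. Section \ref{S6} is devoted to ergodic averages, see Theorem \ref{Terg}.

Two questions are not settled here. One is whether the constants $c$ and $C$ above can be made to agree. The other is the largest admissible support of $m$ for a given $p$.

\section{Preliminaries}\label{S2}

Throughout, $\ell$ is a prime, $p'=p/(p-1)$ and $e(t)=e^{2\pi it}$. The positive constants $c,C,\delta$ may change from line to line. They never depend on $N$, on the width $\varepsilon$ or on the algebra $\M$.

\subsection{Adeles and fractions}

The compact group $\Zh=\prod_\ell\Z_\ell$ carries its Haar probability measure. We work on the open subgroup $\R^d\times\Zh^d$ of the $d$-th power of the adeles. The characters of $\Zh^d$ are $\chi_\theta(x)=e(\theta\cdot x)$, $\theta\in(\Q/\Z)^d$. The \emph{height} $q(\theta)$ is the order of $\theta$, and for an integer $N\geq1$ we put
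\[
\cR_N=\{\theta\in(\Q/\Z)^d:q(\theta)\le N\}.
\]
We call $\theta\ne0$ \emph{$\ell$-primary} if $q(\theta)$ is a power of $\ell$. Every $\theta$ is uniquely a sum of primary elements belonging to distinct primes. A nonzero $\theta$ has distance at least $1/q(\theta)$ from $\Z^d$ in the maximum norm.

Let $\omega(n)$ and $\tau(n)$ count the distinct prime factors and the divisors of $n$, and put $L(N)=\log(16N)/\log\log(16N)$. We use the classical estimates \cite[Chapters 18, 22]{HW}
\begin{equation}\label{arith}
2^{\omega(n)}\le\tau(n)\le e^{CL(N)}\quad(n\le N),\qquad \operatorname{lcm}(1,\dots,N)\le e^{CN},
\end{equation}
and the fact that $(P,2P]$ contains at least $cP/\log P$ primes for $P\geq2$.

\subsection{Noncommutative $L^p$ spaces}

Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tr$. For duality and complex interpolation of the spaces $L^p(\M)$ see \cite{PX}. We write $L^p(Y;\M)$ for $L^p(L^\infty(Y)\overline\otimes\M)$, which for $p<\infty$ is the Bochner space $L^p(Y;L^p(\M))$. The scalar case is $\M=\mathbb C$. The Fourier multiplier with symbol $m$ on $Y=\R^d$, $\Z^d$ or $\Zh^d$ is denoted by $T_m$, and its norm on $L^p(Y;\M)$ by $\|m\|_{p,\M}$.

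We quote three results. Their constants depend only on $p$.

(N1) \emph{Rosenthal's inequality} \cite{JX1}. If $2\le p<\infty$ and $X_j$ are independent $L^p(\M)$-valued random variables with mean zero, then $(\E\|\sum X_j\|_p^p)^{1/p}$ is at most
\[
C_p\max\Big\{\Big(\sum\E\|X_j\|_p^p\Big)^{1/p},\ \Big\|\Big(\sum\E X_j^*X_j\Big)^{1/2}\Big\|_p,\ \Big\|\Big(\sum\E X_jX_j^*\Big)^{1/2}\Big\|_p\Big\}.
\]

(N2) \emph{Mikhlin's theorem}. For $1<p<\infty$ and a smooth symbol $m$ on $\R$, $\|m\|_{p,\M}\le C_p\sup_\xi(|m(\xi)|+|\xi m'(\xi)|)$. This holds because $L^p(\M)$ is a UMD space, see \cite{PX}, \cite[Section 5.3]{HNVW}.

(N3) \emph{The maximal ergodic theorem} \cite{JX2}. Let $1<p<\infty$, let $U$ be a trace-preserving $*$-automorphism, and let $0\le x\in L^p(\M)$. There is $a$ with $\|a\|_p\le C_p\|x\|_p$ and $N^{-1}\sum_{0\le j<N}U^jx\le a$ for all $N$.

\subsection{Cutoffs}

Fix a smooth even function $0\le\eta\le1$ on $\R^d$, equal to $1$ on $[-1,1]^d$ and supported in $[-2,2]^d$, and let $\widehat\varphi=\eta$. Fix a Schwartz function $\psi\ne0$ with $\widehat\psi$ supported in $[-1,1]^d$. A suitable multiple $w$ of $(1+|\cdot|)^{-d-1}*|\psi|^2$ satisfies $|\varphi|\le w\le C(1+|\cdot|)^{-d-1}$, and $\widehat w$ is supported in $[-2,2]^d$. Put $\varphi_\varepsilon(y)=\varepsilon^d\varphi(\varepsilon y)$ and define $w_\varepsilon$ likewise. Poisson summation gives
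\begin{equation}\label{poisson}
\sum_{n\in\Z^d}w_\varepsilon(y-n)e(\zeta\cdot n)=\sum_{j\in\Z^d}\widehat w\big((\zeta+j)/\varepsilon\big)e\big((\zeta+j)\cdot y\big).
\end{equation}

\section{Radial Functions and a Lifting Operator on $\R^d\times\Zh^d$}\label{S3}

\subsection{The Fourier transform of spheres}

The following formula for Ramanujan sums resembles the formula in \cite{TZ} for the Fourier transform of a sphere. Here $\mu$ is the M\"obius function.

\begin{lemma}\label{Lsphere}
For $b\ge1$ and $x\in\Zh^d$,
\[
\sum_{q(\gamma)=b}\chi_\gamma(x)=\sum_{h\mid b}\mu(b/h)\,h^d\,\mathbf 1_{h\Zh^d}(x).
\]
\end{lemma}

\begin{proof}
The elements with $q(\gamma)\mid h$ form the annihilator of $h\Zh^d$, so their characters add up to $h^d\mathbf 1_{h\Zh^d}$. Apply M\"obius inversion.
\end{proof}

Let $e_{i,j}$ denote matrix units. For a primary $\theta$ we set
\[
u_\theta^{\rm c}=e_{\theta,0},\qquad u_\theta^{\rm r}=e_{0,\theta},\qquad
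u_\theta^{\rm d}=\tau(q(\theta))^2\,e_{q(\theta),q(\theta)}\otimes\chi_\theta .
\]

\begin{lemma}\label{Lros}
Let $2\le p<\infty$. For any finite family $a_\theta\in L^p(\M)$ indexed by primary elements,
\[
\Big\|\sum a_\theta\otimes\chi_\theta\Big\|_p\le C_p\max_{t\in\{\rm c,r,d\}}\Big\|\sum a_\theta\otimes u_\theta^t\Big\|_p .
\]
\end{lemma}

\begin{proof}
Put $X_{\ell,j}=\sum_{q(\theta)=\ell^j}a_\theta\chi_\theta$ and $X_\ell=\sum_{j\ge1}X_{\ell,j}$. The $X_\ell$ are independent with mean zero, so (N1) applies. We have $\sum\E X_\ell^*X_\ell=\sum a_\theta^*a_\theta$ and $\sum\E X_\ell X_\ell^*=\sum a_\theta a_\theta^*$, which gives the terms $t=\rm c,r$. Since $\sum_{j\ge1}(j+1)^{-2}<1$,
\[
\|X_\ell\|_p^p\le\sum_j(j+1)^{2p}\|X_{\ell,j}\|_p^p .
\]
Summing over $\ell$ and using $\tau(\ell^j)=j+1$ gives the term $t=\rm d$.
\end{proof}

\subsection{The lifting operator}

\begin{definition}
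For a finitely supported $f:\Z^d\to L^1(\M)\cap\M$ put
\[
f_\theta(y)=\sum_{n\in\Z^d}f(n)\varphi_\varepsilon(y-n)e(-\theta\cdot n),\qquad
Jf(y,x)=\sum_{\theta\in\cR_N}f_\theta(y)\chi_\theta(x),
\]
where $y\in\R^d$ and $x\in\Zh^d$.
\end{definition}

With $\widehat f(\xi)=\sum f(n)e(-n\cdot\xi)$ we have
\begin{equation}\label{ftheta}
\widehat{f_\theta}(\xi)=\eta(\xi/\varepsilon)\widehat f(\theta+\xi).
\end{equation}

\begin{theorem}\label{Tlift}
Let $2\le p<\infty$ and $0<\varepsilon\le(8N^2)^{-1}$. Then
\[
\|Jf\|_{L^p(\R^d\times\Zh^d;\M)}\le e^{CL(N)}\|f\|_{L^p(\Z^d;\M)},\qquad C=C(p,d).
\]
\end{theorem}

\begin{proof}
Let $F_k$ be the part of $Jf$ with $\omega(q(\theta))=k$. By \eqref{arith} only $k\le CL(N)$ occur, so it suffices to bound each $F_k$.

Colour the primes up to $N$ independently and uniformly with $k$ colours. Let $F$ be the part of $F_k$ in which the prime factors of $q(\theta)$ receive distinct colours. Then $F_k=(k^k/k!)\,\E F$ and $k^k/k!\le e^k$. It is therefore enough to bound $F$ for a fixed colouring. For $k=0$ no colouring is needed and $F=F_0$.

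Each frequency of $F$ is uniquely $\theta_1+\dots+\theta_k$, where $\theta_i$ is primary for a prime of colour $i$. Different colours involve independent coordinates of $\Zh^d$, so we may regard $\chi_{\theta_i}$ as belonging to the $i$-th factor of a tensor product. Apply Lemma \ref{Lros} to these factors in turn, each time absorbing the other factors and $L^\infty(\R^d)$ into the algebra. This gives
\begin{equation}\label{iter}
\|F\|_p\le C_p^k\max_{t\in\{\rm c,r,d\}^k}\Big\|\sum_{q(\theta_1)\cdots q(\theta_k)\le N}f_{\theta_1+\dots+\theta_k}\otimes u^{t_1}_{\theta_1}\otimes\dots\otimes u^{t_k}_{\theta_k}\Big\|_p .
\end{equation}

Fix $t$. Let $\alpha,\beta,\gamma$ be the sums of those $\theta_i$ for which $t_i$ is $\rm c,r,d$, respectively. Empty sums are $0$. These three elements determine all the $\theta_i$. Let $\mathcal A$ and $\mathcal B$ be the sets of possible values of $\alpha$ and $\beta$, and let $\mathcal D$ be the set of possible values of $b=q(\gamma)$. The integers $q(\alpha)$, $q(\beta)$, $b$ are pairwise coprime. For $b\in\mathcal D$ every $\gamma$ of height $b$ is possible. Hence the norm on the right of \eqref{iter} equals
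\begin{equation}\label{blocks}
\Big(\sum_{b\in\mathcal D,\ b\le N}\tau(b)^{2p}\|W_bf\|_p^p\Big)^{1/p},
\end{equation}
where $W_bf$ is the matrix-valued function
\[
W_bf(y,x)=\Big[\mathbf 1_{q(\alpha)q(\beta)b\le N}\sum_{q(\gamma)=b}f_{\alpha+\beta+\gamma}(y)\chi_\gamma(x)\Big]_{\alpha\in\mathcal A,\,\beta\in\mathcal B}.
\]
We need two endpoint estimates, whose proofs are postponed.

\begin{claim}\label{C1}
$\sum_b\|W_bf\|_2^2\le\|f\|_2^2$.
\end{claim}

\begin{claim}\label{C2}
$\|W_bf\|_\infty\le C\tau(b)\log(2N)\|f\|_\infty$.
\end{claim}

Interpolate the linear map $f\mapsto(W_bf)_b$ between these estimates. By \eqref{arith}, the quantity \eqref{blocks} is at most $e^{CL(N)}\|f\|_p$. The factors $e^k$ and $C_p^k$ are also at most $e^{CL(N)}$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Claim \ref{C1}]
The map $(\alpha,\beta,\gamma)\mapsto\alpha+\beta+\gamma$ is injective, so the left side is at most $\sum_{\theta\in\cR_N}\|f_\theta\|_2^2$. Distinct points of $\cR_N$ are $N^{-2}$-separated, and $4\varepsilon<N^{-2}$. Now use \eqref{ftheta} and Plancherel's theorem.
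\end{proof}

\begin{proof}[Proof of Claim \ref{C2}]
Fix $b,y,x$. Only indices with $q(\alpha),q(\beta)\le N/b$ matter. Let $V$ be the matrix on these indices obtained from $W_bf(y,x)$ by omitting the indicator function. By Lemma \ref{Ls�here}, $V=\sum_{h\mid b}\mu(b/h)V_h$, where
\[
V_h(\alpha,\beta)=h^d\sum_{n\equiv x\ (h)}\varphi_\varepsilon(y-n)\,e(-\alpha\cdot n)f(n)e(-\beta\cdot n).
\]
We assert that
\begin{equation}\label{orth}
h^d\sum_{n\equiv x\ (h)}w_\varepsilon(y-n)e\big((\alpha-\alpha')\cdot n\big)=\mathbf 1_{\alpha=\alpha'}\,\widehat w(0).
\end{equation}
To see this, expand the congruence condition into the characters $\chi_\gamma$ with $q(\gamma)\mid h$, and apply \eqref{poisson} to $\zeta=\alpha-\alpha'+\gamma$. Since $q(\zeta)\le(N/b)^2h\le N^2$, the sum vanishes unless $\zeta=0$. By coprimality, $\zeta=0$ forces $\gamma=0$ and $\alpha=\alpha'$. This proves \eqref{orth}, and the same identity holds for the indices $\beta$.

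Let $v_\alpha,v'_\beta$ be vectors in the Hilbert space on which $\M$ acts. Then $|\sum\langle V_h(\alpha,\beta)v'_\beta,v_\alpha\rangle|$ is at most
\[
\|f\|_\infty\,h^d\sum_{n\equiv x\ (h)}w_\varepsilon(y-n)\Big\|\sum_\beta e(-\beta\cdot n)v'_\beta\Big\|\,\Big\|\sum_\alpha e(\alpha\cdot n)v_\alpha\Big\| .
\]
The Cauchy--Schwarz inequality and \eqref{orth} give $\|V_h\|\le\widehat w(0)\|f\|_\infty$. Thus $\|V\|\le C\tau(b)\|f\|_\infty$.

It remains to restore the indicator. Label the row $\alpha$ by $i=q(\alpha)$ and the column $\beta$ by $j=\lfloor N/(bq(\beta))\rfloor$. We keep the entries with $i\le j$. By repeated bisection, the set $\{1\le i\le j\le N\}$ is a disjoint union of $O(\log 2N)$ families of rectangles, where two rectangles in the same family share no row and no column. Restriction to one family does not increase the operator norm, and the claim follows.
\end{proof}

Let $P_N$ be the multiplier on $\Zh^d$ with symbol $\mathbf 1_{\cR_N}$.

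\begin{corollary}\label{Cproj}
For $1<p<\infty$, the norm of $P_N$ on $L^p(\Zh^d;\M)$ is at most $e^{CL(N)}$.
\end{corollary}

\begin{proof}
By duality we may assume $p\ge2$. Let $F$ be a trigonometric polynomial on $\Zh^d$ of period $Q$. Take $\varepsilon\le(8QN^2)^{-1}$, $0<\delta\le\varepsilon$ and $f(n)=F(n)\psi(\delta n)$. By \eqref{ftheta}, $Jf(y,x)=\psi(\delta y)P_NF(x)$. Moreover, $\delta^{d/p}\|f\|_p\to\|F\|_p\|\psi\|_p$ as $\delta\to0$. Apply Theorem \ref{Tlift}.
\end{proof}

\section{The Multiplier Theorem on $\Z^d$}\label{S4}

In this section $r\ge1$ is an integer and
\begin{equation}\label{range}
(2r)'\le p\le2r,\qquad 0<\varepsilon\le(8rN^{2r})^{-1}.
\end{equation}

\begin{proposition}\label{Pboth}
Under \eqref{range}, both $J$ and its adjoint $J^*$ have norm at most $e^{CL(N)}$ between the corresponding $L^p$ spaces, where $C=C(r,d)$.
\end{proposition}

\begin{proof}
By duality, interpolation and Theorem \ref{Tlift}, it suffices to bound $J^*$ for $p=2r$. Let $F(y,x)$ be a finite sum of products of a Schwartz function, a character and an element of $L^1(\M)\cap\M$. Such functions are dense. We have $J^*F(n)=G(n,n)$, where $G$ is obtained by applying $P_N$ in $x$ and convolving with $\varphi_\varepsilon$ in $y$. By Corollary \ref{Cproj}, $\|G\|_{2r}\le e^{CL(N)}\|F\|_{2r}$.

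Expanding the product gives
\[
\tr(G^*G)^r(y,x)=\sum_{q(\zeta)\le N^{2r}}g_\zeta(y)\chi_\zeta(x),
\]
where the $g_\zeta$ are Schwartz functions with spectrum in $[-4r\varepsilon,4r\varepsilon]^d$. Since $4r\varepsilon<N^{-2r}$, Poisson summation shows that $\sum_ng_\zeta(n)e(\zeta\cdot n)$ vanishes for $\zeta\ne0$ and equals $\int g_0$ for $\zeta=0$. Therefore $\|J^*F\|_{2r}=\|G\|_{2r}$.
\end{proof}

\begin{theorem}\label{Tupper}
Assume \eqref{range}. Let $m$ be a multiplier on $\R^d$ supported in $[-\varepsilon,\varepsilon]^d$, let $\sigma$ be a multiplier on $\Zh^d$, and put
\[
\m(\xi)=\sum_{\theta\in\cR_N}\sigma(\theta)m(\xi-\theta),\qquad\xi\in\T^d.
\]
Then, with $C=C(r,d)$,
\[
\|\m\|_{p,\M}\le e^{CL(N)}\|m\|_{p,\M}\|\sigma\|_{p,\M}.
\]
In particular, taking $\sigma=1$ and $\M=\mathbb C$, inequality \eqref{IW} holds with $\mathbf C=e^{CL(N)}$.
\end{theorem}

\begin{proof}
Since $\eta(\xi/\varepsilon)=1$ on the support of $m$, formula \eqref{ftheta} gives
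$T_\m=J^*(T_m\otimes T_\sigma)J$. Apply Proposition \ref{Pboth} and Fubini's theorem.
\end{proof}

\begin{remark}
A Hilbert space embeds as a space of columns in every Schatten class, and $J$ acts entrywise. The same factorization therefore proves \eqref{IW} for Hilbert-valued functions and operator-valued symbols $m$.
\end{remark}

\section{The Heat Equation on $\Zh^d$ and Lower Bounds}\label{S5}

In this section $\M=\mathbb C$. We first recall de Leeuw's restriction argument \cite{dL}.

\begin{lemma}\label{Lrestr}
Let $1<p<\infty$, let $\m$ be continuous on $\T^d$, and let $\sigma$ be its restriction to $(\Q/\Z)^d$. Then $\|\sigma\|_{p,\mathbb C}\le\|\m\|_{p,\mathbb C}$.
\end{lemma}

\begin{proof}
For trigonometric polynomials $F,F'$ on $\Zh^d$ put $f(n)=F(n)e^{-\pi\delta^2|n|^2/p}$ and $f'(n)=F'(n)e^{-\pi\delta^2|n|^2/p'}$. As $\delta\to0$, we have $\delta^{d/p}\|f\|_p\to\|F\|_p$ and $\delta^{d/p'}\|f'\|_{p'}\to\|F'\|_{p'}$. Parseval's identity and the continuity of $\m$ give $\delta^d\sum_n(T_\m f)f'\to\int(T_\sigma F)F'$. The lemma follows by duality.
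\end{proof}

The next theorem makes no arithmetic assumption on the support of the multiplier.

\begin{theorem}\label{Tlower}
Let $1<p<\infty$, $p\ne2$, and $A\ge1$. There is $c=c(p,A)>0$ such that the following holds for all large $N$. Let $\m$ be continuous on $\T^d$ and equal to $1$ on $\cR_N$. Suppose that $\m(\cdot,0,\dots,0)$ vanishes outside a union of at most $N^A$ arcs of total length at most $N^{-1/A}$. Then
\[
\|\m\|_{p,\mathbb C}\ge e^{cL(N)}.
\]
\end{theorem}

\begin{proof}
Put $\Lambda=\|\m\|_{p,\mathbb C}$, so that $1\le\|\m\|_\infty\le\Lambda$. Let $\mathcal P$ be the set of primes in $(P,2P]$, where $P=(\log N)^4$. Set
\[
n=|\mathcal P|,\qquad k=\lfloor\log N/\log2P\rfloor,\qquad B=8A+2.
\]
For large $N$ we have $k\ge cL(N)$ and $n\ge k^3$.

For $S\subset\mathcal P$ let $q_S=\prod_{\ell\in S}\ell$. Let $\sigma_S$ be the mean of $\m(v/q_S,0,\dots,0)$ over the reduced residues $v$ modulo $q_S$. There are at least $q_S/3$ such residues. If $|S|\le k$, then $q_S\le N$. If $|S|>4Ak$, then $q_S\ge N^{2A}$, and at most $q_SN^{-1/A}+N^A$ of the points $v/q_S$ lie in the given arcs. Thus
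\begin{equation}\label{sigmaS}
\sigma_S=1\quad(|S|\le k),\qquad|\sigma_S|\le6\Lambda N^{-1/A}\quad(|S|>4Ak),
\end{equation}
and $|\sigma_S|\le\Lambda$ in all cases. Consider
\[
H(z)=\Big(1+\frac zn\Big)^{-n}\sum_{S\subset\mathcal P}\sigma_S\Big(\frac zn\Big)^{|S|},\qquad|z|\le2Bk.
\]
In this disc $(1+z/n)^n=(1+o(1))e^z$. We estimate $H$ in three regions.

\emph{A sector.} For $\ell\in\mathcal P$ choose $v_\ell\in\{1,\dots,\ell-1\}$ independently and uniformly. Put
\[
g_\ell=\sqrt2\operatorname{Re}\chi_{(v_\ell/\ell,0,\dots,0)},\qquad U_a=\prod_{\ell\in\mathcal P}(1+ag_\ell)\quad(a\in\mathbb C).
\]
The function $t\mapsto U_{ae^{-t}}$ solves the heat equation on $\Zh^d$ whose symbol is $\omega(q(\theta))$. With $\sigma$ as in Lemma \ref{Lrestr}, expansion into characters gives
\begin{equation}\label{pair}
\E_v\int(T_\sigma U_a)U_b=\sum_S\sigma_S(ab)^{|S|}.
\end{equation}
The $g_\ell$ are independent and bounded, with mean $0$ and variance $1$. For small $a=a_1+ia_2$, Taylor's formula gives
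\[
\log\|1+ag_\ell\|_p=\tfrac12\big((p-1)a_1^2+a_2^2\big)+O(|a|^3).
\]
Take $b=(p-1)a_1-ia_2$. Since $(p-1)(p'-1)=1$, the quantity $\log\|1+bg_\ell\|_{p'}$ has the same expansion. Moreover,
\[
ab=(p-1)a_1^2+a_2^2+i(p-2)a_1a_2 .
\]
Hence $\|U_a\|_p\|U_b\|_{p'}=\exp(n\operatorname{Re}(ab)+O(n|a|^3))$.

As $a$ varies, $z=nab$ covers the sector $|\arg z|\le\vartheta$, where $\tan\vartheta=|p-2|/(2\sqrt{p-1})$. Here $\vartheta>0$ because $p\ne2$. For $|z|\le2Bk$ we have $n|a|^3\le Ck^{3/2}n^{-1/2}\le C$. Lemma \ref{Lrestr} and \eqref{pair} now give
\begin{equation}\label{H1}
|H(z)|\le C\Lambda\qquad(|\arg z|\le\vartheta,\ |z|\le2Bk).
\end{equation}

\emph{A small disc.} For $|z|\le k/20$, \eqref{sigmaS} and $\binom njn^{-j}\le1/j!$ give
\begin{equation}\label{H2}
|1-H(z)|\le C\Lambda e^{|z|}\sum_{j>k}\frac{|z|^j}{j!}\le C\Lambda e^{k/20}20^{-k}e^{k}\le C\Lambda e^{-k}.
\end{equation}

\emph{The point $Bk$.} We have $\sum_{j\le4Ak}(Bk)^j/j!\le2^{4Ak}e^{Bk/2}$. Therefore \eqref{sigmaS} gives
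\begin{equation}\label{H3}
|H(Bk)|\le C\Lambda2^{4Ak}e^{-Bk/2}+6\Lambda N^{-1/A}\le C\Lambda e^{-k}.
\end{equation}

Let $\varpi\in(0,1)$ be the harmonic measure, at the point $B$, of the inner arc of the domain $\{1/20<|z|<2B,\ |\arg z|<\vartheta\}$. It depends only on $p$ and $A$. By \eqref{H1} and \eqref{H2}, the two-constants theorem applied to $1-H(kz)$ yields $|1-H(Bk)|\le C\Lambda e^{-\varpi k}$. Adding \eqref{H3}, we get $1\le C\Lambda e^{-\varpi k}$, as required.
\end{proof}

\begin{corollary}\label{Csharp}
Assume \eqref{range} and $p\ne2$. Let $\mathbf C$ be the least constant for which \eqref{IW} holds for all $m$ supported in $[-\varepsilon,\varepsilon]^d$. Then, for all large $N$ and uniformly in $\varepsilon$,
\[
\exp\Big(\frac{c\log N}{\log\log N}\Big)\le\mathbf C\le\exp\Big(\frac{C\log N}{\log\log N}\Big).
\]
\end{corollary}

\begin{proof}
The upper bound is Theorem \ref{Tupper}. For the lower bound take $m(\xi)=\eta(2\xi/\varepsilon)$, whose multiplier norm is at most $\|\varphi\|_1$. Since $p\ne2$, we have $r\ge2$. On the first axis the resulting multiplier is therefore supported in at most $N^2$ arcs of total length at most $N^{-2}$. Apply Theorem \ref{Tlower} with $A=2$.
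\end{proof}

\begin{remark}
Theorem \ref{Tlower} also applies to any continuous multiplier that equals $1$ on $\cR_N$ and is supported within distance $N^{-3K}$ of $\cR_{N^K}$, for a fixed integer $K\geq1$. Thus a superpolynomial enlargement of the denominators, such as the one in \cite{IW} and \cite{Tao}, is necessary for bounded or polylogarithmic constants.
\end{remark}

\section{Polynomial Ergodic Averages on von Neumann Algebras}\label{S6}

From now on $d=1$, and $P\in\Z[t]$ has degree $D\ge1$ and leading coefficient $c_P$. For a family of self-adjoint elements put
\[
\|(x_n)\|_{p,\max}=\inf\{\|a\|_p:\ -a\le x_n\le a\ \text{for all }n\}.
\]
This quantity satisfies the triangle inequality and is at most $\sum\|x_n\|_p$. All multipliers on $\Z$ in this section have real summable kernels, so they preserve self-adjointness.

\subsection{Averages on the integers}

We need a version of the Rademacher--Menshov inequality.

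\begin{lemma}\label{LRM}
For self-adjoint $x_0,\dots,x_{2^l}\in L^p(\M)$,
\[
\|(x_n-x_0)_n\|_{p,\max}\le(l+1)\max_{\epsilon_n=\pm1}\Big\|\sum_n\epsilon_n(x_{n+1}-x_n)\Big\|_p .
\]
\end{lemma}

\begin{proof}
For $0\le i\le l$ put $y_{i,j}=x_{(j+1)2^i}-x_{j2^i}$ and $S_i=\sum_j\epsilon_jy_{i,j}$, with independent random signs. Then $\pm y_{i,j}=\E(\pm\epsilon_jS_i)\le\E|S_i|$. Each $x_n-x_0$ is a sum of elements $y_{i,j}$ with distinct $i$. Hence $\pm(x_n-x_0)\le\sum_i\E|S_i|$, and each $S_i$ is one of the sums in the statement.
\end{proof}

Fix $1<p<\infty$ and an integer $r$ with $(2r)'<p<2r$, and put $\kappa=1/(8r)$. Fix $\lambda\in(1,2]$ and a real $\rho\in C_c^\infty(0,\infty)$. Constants may now depend on these data and on $P$. Writing $R=\lambda^n$, define
\begin{gather*}
\mathfrak a_n(\xi)=\frac1R\sum_{j}\rho(j/R)e(-P(j)\xi),\qquad G(\theta)=\int_{\Zh}\chi_\theta(-P(x))\,dx,\\
\Phi(\beta)=\int\rho(t)e(-c_Pt^D\beta)\,dt,\qquad m_n(\beta)=\Phi(R^D\beta)\eta(R^{D-\kappa}\beta).
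\end{gather*}
The function $\Phi$ is Schwartz. Hence $m_n(\beta)=\Psi_n(R^D\beta)$, where $(\Psi_n)$ is bounded in the Schwartz space and $\Psi_n(0)=\Phi(0)$.

We use three standard estimates from the circle method \cite{V}, \cite{B}:
\begin{itemize}
\item[(a)] $|G(\theta)|\le Cq(\theta)^{-\delta}$;
\item[(b)] $|\mathfrak a_n(\xi)|\le CR^{-\delta}$, unless $\xi$ is within $R^{\kappa-D}$ of a fraction of height at most $R^\kappa$;
\item[(c)] $\mathfrak a_n(\theta+\beta)=G(\theta)\Phi(R^D\beta)+O(R^{2\kappa-1})$ if $q(\theta)\le2R^\kappa$ and $|\beta|\le2R^{\kappa-D}$.
\end{itemize}
The first two follow from Weyl's inequality, with Dirichlet's theorem and partial summation for (b). For (c), split $j$ into classes modulo $q(\theta)$ and compare each sum with an integral.

For $s\ge0$ put $\mathcal S_s=\{\theta:2^{s-1}<q(\theta)\le2^s\}$, $\varepsilon_s=(8r4^{rs})^{-1}$ and
\[
\Sigma_s[m](\xi)=\sum_{\theta\in\mathcal S_s}G(\theta)m(\xi-\theta).
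\]

\begin{lemma}\label{Lshell}
If $(2r)'\le p_1\le2r$ and $m$ is supported in $[-\varepsilon_s,\varepsilon_s]$, then
$\|\Sigma_s[m]\|_{p_1,\M}\le C2^{-\delta s}\|m\|_{p_1,\M}$.
\end{lemma}

\begin{proof}
The operator $T_G$ is convolution with a probability measure on $\Zh$. By Corollary \ref{Cproj}, the symbol $\sigma=G\mathbf 1_{\mathcal S_s}$ has norm $e^{O(L(2^s))}=2^{o(s)}$ on every $L^{p_2}$ with $1<p_2<\infty$. By (a), its norm on $L^2$ is at most $C2^{-\delta s}$. Interpolation gives $\|\sigma\|_{p_1,\M}\le C2^{-\delta s}$. Apply Theorem \ref{Tupper} with $N=2^s$.
\end{proof}

Since $(2r+1)\kappa<1$, there is an integer $n^*$ such that $m_n$ is supported in $[-\varepsilon_s,\varepsilon_s]$ whenever $n\ge n^*$ and $2^s\le2\lambda^{\kappa n}$. Let $n_s$ be the least $n$ satisfying these two inequalities. Define $E_n$ by
\begin{equation}\label{decomp}
\mathfrak a_n=E_n+\sum_{s:\ n_s\le n}\Sigma_s[m_n]\qquad(n\ge0).
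\end{equation}

\begin{proposition}\label{Pmax}
We have $\|E_n\|_{p,\M}\le C\lambda^{-\delta n}$. For self-adjoint $f\in L^p(\Z;\M)$,
\begin{equation}\label{maxs}
\big\|(T_{\Sigma_s[m_n]}f)_{n\ge n_s}\big\|_{p,\max}\le C2^{-\delta s}\|f\|_p .
\end{equation}
\end{proposition}

\begin{proof}
For a fixed $n$, the bumps in \eqref{decomp} have disjoint supports. Estimates (b), (c) and the decay of $\Phi$ therefore give $\sup|E_n|\le C\lambda^{-\delta n}$. By Lemma \ref{Lshell}, $E_n$ is bounded uniformly in $n$ on $L^{2r}$ and on $L^{(2r)'}$. Interpolation with $L^2$ proves the first assertion.

To prove \eqref{maxs}, let $Q=\operatorname{lcm}(1,\dots,2^s)$ and $\varepsilon'=\varepsilon_s/(2Q)$. The group $Q^{-1}\Zh$ is the ball of radius $2^s$ in the metric of \cite{TZ}, and its image in $\Q/\Z$ contains $\mathcal S_s$. By \eqref{arith} we can choose $l\le s+C$ so that $2\lambda^{(\kappa-D)n}\le\varepsilon'$ for $n\ge2^l$.

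\emph{Small scales: $n_s\le n\le n_s+2^l$.} The properties of $\Psi_n$ give
\[
|(m_{n+1}-m_n)(\beta)|+|\beta(m_{n+1}-m_n)'(\beta)|\le C\min\big\{\lambda^{Dn}|\beta|,(\lambda^{Dn}|\beta|)^{-1}\big\}.
\]
By (N2), all finite sums $\sum_{n\ge n_s}\epsilon_n(m_{n+1}-m_n)$ have multiplier norm at most $C$. Lemmas \ref{LRM} and \ref{Lshell} bound the contribution of these scales, including the initial term, by $C(s+1)2^{-\delta s}\|f\|_p$.

\emph{Large scales: $n>n_s+2^l$.} Here $m_n$ is supported in $[-\varepsilon',\varepsilon']$ and $3\varepsilon'<1/Q$. Consequently
\[
\Sigma_s[m_n](\xi)=\Sigma_s[\eta(\cdot/\varepsilon')](\xi)\sum_{j\bmod Q}m_n(\xi-j/Q).
\]
Let $g$ be the image of $f$ under the first factor. Lemma \ref{Lshell} gives $\|g\|_p\le C2^{-\delta s}\|f\|_p$. The second factor has kernel $QK_n\mathbf 1_{Q\Z}$, where $\widehat{K_n}=m_n$. The function $K_n$ is real and satisfies $|K_n(y)|\le CR^{-D}(1+R^{-D}|y|)^{-2}$. With $h=R^D/Q\ge1$, it follows that
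\[
\pm T_{\Sigma_s[m_n]}f(x)\le C\sum_{i\ge0}2^{-i}\,\frac1{2^ih}\sum_{|j|\le2^ih}|g|(x-Qj).
\]
By (N3), applied to the shifts by $\pm Q$, the right sides have a common majorant of norm at most $C\|g\|_p$. This proves \eqref{maxs}, after decreasing $\delta$.
\end{proof}

\subsection{The ergodic theorem}

Let $U$ be a trace-preserving $*$-automorphism of $\M$. For a multiplier $\m$ with summable kernel $K$ put $\m(U)=\sum_jK(j)U^j$. We recall Calder\'on's transference argument.

\begin{lemma}\label{Ltrans}
Suppose that multipliers $\m_n$ with real summable kernels satisfy $\|(T_{\m_n}f)\|_{p,\max}\le\Lambda\|f\|_p$ for all self-adjoint $f\in L^p(\Z;\M)$. Then $\|(\m_n(U)x)\|_{p,\max}\le\Lambda\|x\|_p$ for all self-adjoint $x\in L^p(\M)$.
\end{lemma}

\begin{proof}
By weak compactness of the majorants, it suffices to treat a finite family. By approximation in $\ell^1$, we may assume that the kernels are supported in $[-k_0,k_0]$. Put $f(j)=U^{-j}x$ for $|j|\le k+k_0$, and $f(j)=0$ otherwise. For $|j|\le k$ we have $T_{\m_n}f(j)=U^{-j}\m_n(U)x$. If $a$ majorizes all $\pm T_{\m_n}f$, then $U^ja(j)$ majorizes all $\pm\m_n(U)x$. Choose $|j|\le k$ minimizing $\|a(j)\|_p$, and let $k\to\infty$.
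\end{proof}

A sequence $x_N$ converges to $y$ \emph{bilaterally almost uniformly} if for every $\epsilon>0$ there is a projection $\mathsf e$ with $\tr(1-\mathsf e)\le\epsilon$ and $\|\mathsf e(x_N-y)\mathsf e\|_\infty\to0$.

\begin{theorem}\label{Terg}
Let $1<p<\infty$, let $P\in\Z[t]$ be nonconstant, and put $M_N=N^{-1}\sum_{j=1}^NU^{P(j)}$. Then the following assertions hold.
\begin{itemize}
\item[(i)] For $0\le x\in L^p(\M)$ there is $a\in L^p(\M)$ with $M_Nx\le a$ for all $N$ and $\|a\|_p\le C(p,P)\|x\|_p$.
\item[(ii)] For every $x\in L^p(\M)$, the sequence $M_Nx$ converges bilaterally almost uniformly.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Take $\lambda=2$ and $\rho\ge\mathbf 1_{[1,2]}$. By \eqref{decomp}, Proposition \ref{Pmax} and Lemma \ref{Ltrans}, there is $a_0$ with $\mathfrak a_n(U)x\le a_0$ for all $n\geq0$ and $\|a_0\|_p\le C\|x\|_p$. Then
\[
M_Nx\le N^{-1}\sum_{2^n\le N}2^n\mathfrak a_n(U)x\le2a_0.
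\]

(ii) On $L^2(\M)$ write $U=\int_\T e(-\xi)\,d\mathsf E(\xi)$. If $B=-B$, then $\mathsf E(B)$ preserves self-adjointness. By Weyl's equidistribution theorem, $M_N$ converges strongly on $L^2$ to
\[
\Pi=\sum_{s\geq0}\Pi_s,\qquad\text{where}\quad\Pi_s=\sum_{\theta\in\mathcal S_s}G(\theta)\mathsf E(\{\theta\}).
\]
The operator $\Pi$ extends to a contraction on $L^p$. We may assume that $x$ is self-adjoint.

We first show that for self-adjoint $x'\in L^2$, any $\lambda$, and any $\rho$ with $\int\rho=1$,
\begin{equation}\label{tail}
\lim_{k\to\infty}\big\|(\mathfrak a_n(U)x'-\Pi x')_{n\ge k}\big\|_{2,\max}=0 .
\end{equation}
Use \eqref{decomp} and the geometric bounds of Proposition \ref{Pmax} with $p=2$, transferred by Lemma \ref{Ltrans}. They reduce \eqref{tail} to the same assertion for the sequence $\Sigma_s[m_n](U)x'-\Pi_sx'$ with $s$ fixed. By \eqref{maxs}, it suffices to check this for a dense set of self-adjoint $x'$. The elements whose spectral measure vanishes on $\{0<\operatorname{dist}(\xi,\mathcal S_s)<\epsilon\}$ for some $\epsilon>0$ form such a set. For these elements the sequence is eventually zero. This proves \eqref{tail}.

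Now let $\epsilon>0$. By (i), we can choose a self-adjoint $x'\in L^1\cap\M$ and an element $a$ such that
\[
\pm(M_N-\Pi)(x-x')\le a\quad\text{for all }N,\qquad\|a\|_p^p\le\epsilon^{p+1}.
\]
Take $\lambda$ close to $1$, and take $\rho$ of integral $1$ close to $\mathbf 1_{[0,1]}$ in $L^1$. For large $N$ and $\lambda^n\le N<\lambda^{n+1}$ we then have $\|M_Nx'-\mathfrak a_n(U)x'\|_\infty\le\epsilon$. By \eqref{tail} there is $a'$ with $\|a'\|_2^2\le\epsilon^3$ and $\pm(\mathfrak a_n(U)x'-\Pi x')\le a'$ for large $n$.

The projection $\mathsf e=\mathbf 1_{[0,\epsilon]}(a)\wedge\mathbf 1_{[0,\epsilon]}(a')$ satisfies
\[
\tr(1-\mathsf e)\le2\epsilon,\qquad\limsup_N\|\mathsf e(M_Nx-\Pi x)\mathsf e\|_\infty\le3\epsilon .
\]
Intersect these projections along a sequence of values of $\epsilon$ with arbitrarily small sum. This proves that $M_Nx\to\Pi x$ bilaterally almost uniformly.
\end{proof}

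\end{document}
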